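\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}

\title{The Action Spectrum of an Integrable Real Form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The actions of the closed orbits on an energy level form a set of real numbers, which does not record which orbit contributes which number. We prove that for real analytic integrable systems this set determines the dynamics up to finite coverings, on a dense open part of every twist family of Liouville tori with transcendental actions. Nothing is assumed about singularities or multiplicities. The same holds for the Laplace spectrum of an analytically integrable metric. For real forms of algebraic integrable systems with full monodromy the transcendence is automatic, and the spectrum of one real form determines the complex energy level up to isogeny. This applies to ellipsoids with distinct axes in every dimension.
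\end{abstract}

\section{Background and outline}

Arathoon and Fontaine \cite{AF} showed that one holomorphic Hamiltonian system can have very different real forms, and they ended by asking what one real form can tell us about another. If we are given the Hamiltonian, analytic continuation recovers the complex system. It is harder to say how little of the real dynamics is enough. We show that for integrable systems one set of numbers can suffice: the actions of the closed orbits on a single energy level. For a geodesic flow this is the unmarked length spectrum.

If each action is marked with the homology class of its orbit in a Liouville torus, a Legendre transform recovers the energy level in action variables. The difficulty is to do without the marking. Zelditch \cite{Ze} proved that the Laplace spectrum determines the metric within a class of analytic surfaces of revolution with one equator and simple length spectrum. He asked about other surfaces and about integrable systems in higher dimensions. Abbondandolo and Mazzucchelli \cite{AM} study the marked spectrum of spheres of revolution. We know of no earlier result which recovers the marking for general analytic integrable systems. Our conclusion concerns the flow, so it is weaker than Zelditch's in his class.

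\subsection{Integrable levels}

A family of Liouville tori with twist is described by a homogeneous function $T$ on a cone in $\R^n$. Its values at lattice points are the actions of the closed orbits. We call the family \emph{transcendental} if $T$ is not a first integral of an algebraic vector field. Two families are \emph{isogenous} if their functions differ by a rational linear map, in which case their Reeb flows have a common finite cover.

We also have to account for closed orbits in singular fibres, which may be arbitrarily degenerate. We show that a bounded multiple of every action is a critical value of an integral linear form on one of finitely many manifolds, all definable in an o-minimal structure. O-minimality was applied to integrable flows by Taimanov \cite{Ta}. For recent work on their entropy see \cite{CJ,LLZ}.

\subsection{Rigidity of the spectrum}

Coincidences between two spectra now become lattice points on a definable set. Following the strategy of Pila and Zannier \cite{PZ}, we apply the counting theorem of Pila and Wilkie \cite{PW} and obtain our main result.

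\begin{Theorem*}
Let $\Sigma$ and $\Sigma'$ be compact energy levels of contact type of two real analytic integrable systems with $n\ge2$ degrees of freedom. Suppose that every action of a closed orbit of $\Sigma$ is the action of a closed orbit of $\Sigma'$. Then every transcendental twist family in $\Sigma$ is, on a dense open subset, locally isogenous to families of Liouville tori in $\Sigma'$.
\end{Theorem*}

The precise version, Theorem~\ref{main}, explains almost every coincidence of actions by one of finitely many rational matrices. Examples show that transcendence cannot be dropped and that finite covers cannot be avoided.

\subsection{Geodesic flows}

Comparing a level with itself gives enough control of multiplicities to exclude cancellation in the wave trace. The theorem therefore holds for the Laplace spectrum as well. On a surface, one nondegenerate hyperbolic leaf is enough to produce a transcendental family.

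\subsection{Real forms and complexification}

Finally we consider real forms of systems whose complex level is fibred by abelian varieties. Here we use the Ax--Schanuel theorem of \cite{BCFN}, in the spirit of its application to periods in \cite{BaT}.

\begin{Theorem*}
Suppose that $\Sigma$ and $\Sigma'$ are real forms of algebraic levels, and that $\Sigma$ has a twist family whose complex level has Zariski dense monodromy in $\Sp_{2n}$. If the action spectrum of $\Sigma$ is contained in that of $\Sigma'$, then this complex level is algebraically isogenous to a complex level of $\Sigma'$.
\end{Theorem*}

\section{Integrable levels}

\subsection{Actions and twist families}

\begin{Definition}
An \emph{integrable level} is a compact regular level $\Sigma$ of an analytic function $H$ on a real analytic symplectic manifold of dimension $2n\ge4$, together with
\begin{itemize}\itemsep=0pt
\item an analytic $1$-form $\lambda$ on $\Sigma$ with $d\lambda=\omega|_\Sigma$ and $\lambda(X_H)>0$,
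\item analytic functions $f_2,\dots,f_n$ near $\Sigma$ such that $H,f_2,\dots,f_n$ commute and have independent differentials on a dense subset of $\Sigma$.
\end{itemize}
Its \emph{action spectrum} $\Spec\Sigma$ is the set of integrals of $\lambda$ over closed orbits, including iterated ones. No multiplicities are recorded.
\end{Definition}

Thus $\Spec\Sigma$ is the set of periods of the Reeb flow $\varphi_t$ of $X_H/\lambda(X_H)$. This flow preserves $\lambda$ and the map $F=(f_2,\dots,f_n)\colon\Sigma\to\R^{n-1}$. For a geodesic flow, $\Spec\Sigma$ is the length spectrum. A compact regular level of an analytic mechanical system also carries such a form $\lambda$, differing from $p\,dq$ by an exact form; see \cite{HZ}.

Consider a family of Liouville tori $L_b$, with $b$ in an open set $U\subset\R^{n-1}$, and fix a continuous basis of their first homology. The periods of $\lambda$ give an analytic immersion $I\colon U\to\R^n$. The frequency vector $\nu(b)$ is normal to the hypersurface $I(U)$, and $\nu\cdot I>0$.

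We speak of a \emph{twist family} if $U$ is a ball, the family extends over its closure, and $b\mapsto\R\nu(b)$ is an embedding of the closed ball. This is the usual isoenergetic nondegeneracy. On the open cone $C=\R_{>0}\,\nu(U)$ define
\[
T(k)=k\cdot I(b)\qquad\text{for } k\in\R_{>0}\,\nu(b).
\]
The function $T$ is analytic and homogeneous of degree one. Its gradient is $I(b)$, so its Hessian has rank $n-1$. For $k\in C\cap\Z^n$, the number $T(k)$ is the action of the closed orbits of class $k$.

\begin{Definition}
A twist family is \emph{transcendental} if there is no non-zero analytic vector field $v$ with algebraic components, on any open subset of $C$, such that $dT(v)=0$. Two twist families are \emph{isogenous} if $T=T'\circ A$ for some $A\in\GL_n(\Q)$. Equivalently, $I=A^{\mathsf T}I'\circ\psi$ for a diffeomorphism $\psi\colon U\to U'$.
\end{Definition}

\begin{Proposition}
Isogenous families have a common finite cover on which the contact forms, and hence the Reeb flows, agree.
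\end{Proposition}

\begin{proof}
In action-angle coordinates $\lambda=I\cdot d\theta+dg$ for some function $g$. The forms $\lambda_u=I\cdot d\theta+u\,dg$, $0\le u\le1$, have the same differential and are positive on $X_H$. The isotopy generated by $-gX_H/\lambda_u(X_H)$ preserves each torus and identifies $\lambda$ with $I\cdot d\theta$. If $I=A^{\mathsf T}I'\circ\psi$, then $I\cdot d\theta=(I'\circ\psi)\cdot d(A\theta)$. So $U\times\R^n/(\Z^n\cap A^{-1}\Z^n)$ covers both families.
\end{proof}

\subsection{Definable sets}

\emph{Subanalytic} will mean globally subanalytic, and \emph{definable} will mean definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. We use cell decomposition, definable choice, Hardt's triviality theorem and the stratification of maps as in \cite{vdD,vdDM}. Two consequences are needed repeatedly.
\begin{itemize}\itemsep=0pt
\item The members of a definable family have boundedly many components, and points in one component are joined by paths from a definable family. The same holds for subanalytic families.
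\item A definable set of dimension at most $d$ has $O(R^d)$ integer points of norm at most $R$, uniformly in definable families.
\end{itemize}
We also use the theorem that the integral of a subanalytic function with respect to some of its variables is a definable function of the others \cite{CLR,CM}.

\subsection{Closed orbits as critical points}

\begin{Proposition}\label{critical}
For an integrable level $\Sigma$ there are finitely many definable $C^1$ submanifolds $S\subset\R^n$ of dimension at most $n-1$, and a constant $N$, with the following property. If $\varphi_t(x)=x$ with $t>0$, then
\begin{equation}\label{crit}
\gamma\cdot p=Mt\qquad\text{and}\qquad\gamma\perp T_pS
\end{equation}
for one of these $S$, a point $p\in S$, an integer $1\le M\le N$ and a vector $\gamma\in\Z^n$ with $|\gamma|\le N(1+t)$.

If $\dim S=n-1$, then $x$ lies on a Liouville torus with action vector $p$, and near $p$ the set $S$ is the action hypersurface of the neighbouring tori. In this case we can take $M=1$ and $\gamma$ to be the class of the orbit. Moreover, the Gauss map of such an $S$ either is an embedding or has image of dimension less than $n-1$.
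\end{Proposition}

\begin{proof}
Embed $\Sigma$ analytically in a Euclidean space. By Hardt's theorem there are finitely many open cells $U$ of regular values over which $F$ is subanalytically trivial, and whose preimages have dense union. Each component of $F^{-1}(U)$ is a family of tori $L_b$ with a subanalytic trivialisation $h_b\colon L\to L_b$. There are finitely many such families, and we treat one at a time.

Choose subanalytic loops forming a basis of $H_1(L;\Z)$, and a continuous subanalytic map $\vartheta\colon L\to(S^1)^n$ taking this basis to the standard one. Transport both by $h_b$. The paths in a fixed subanalytic family have two properties. A path in a ball of radius $r$ has length $O(r)$, because its coordinates have boundedly many monotone pieces. A path in $L_b$ changes each angle of $\vartheta\circ h_b^{-1}$ by a bounded amount, because the preimage of a point of $S^1$ has boundedly many components. The first property shows that the definable map $I\colon U\to\R^n$ is bounded. The second applies in particular to orbit segments of duration at most one.

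Let $\varphi_t(x)=x$, and let $y\in L_b$ be at small distance $r$ from $x$. There is a constant $N_0$ such that each torus meets each closed ball in at most $N_0$ components. The points $\varphi_{mt}(y)$, $0\le m\le N_0$, lie in a ball $B$ of radius $O(r)$ about $x$. Here, and in the rest of this paragraph, the constants in $O(\cdot)$ may depend on $x$ and $t$. Two of these points, say $z$ and $\varphi_{Mt}(z)$ with $1\le M\le N_0$, lie in one component of $L_b\cap B$. Join $\varphi_{Mt}(z)$ to $z$ in $L_b\cap B$ by a path $\sigma$ from a fixed subanalytic family. Together with the orbit segment this gives a loop in $L_b$. Its class $\gamma$ satisfies $|\gamma|\le N(1+t)$, with $N\geq N_0$ independent of all choices. In a chart centred at $x$,
\[
\int_\sigma\lambda=\lambda_x\bigl(z-\varphi_{Mt}(z)\bigr)+O(r^2)=O(r^2),
\]
because $\varphi_{Mt}$ fixes $x$ and preserves $\lambda$. Hence
\begin{equation}\label{quad}
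\gamma\cdot I(b)=Mt+O\bigl(|y-x|^2\bigr),
\end{equation}
where $(\gamma,M)$ depends on $y$ but lies in a finite set.

Let $\mathcal W\subset\Sigma\times\R^n$ be the closure of the set of pairs $(y,I(b))$ with $y\in L_b$. It is compact and definable, and its projection $\mathcal I$ to $\R^n$ has dimension $n-1$. By continuity, \eqref{quad} holds with $q$ in place of $I(b)$ for all $(y,q)\in\mathcal W$ with $y$ near $x$.

If $(y,q)\in\mathcal W$ and $y$ is not on a torus of the family, then $(F(y),q)$ lies in the frontier of the graph of $I$. Such $q$ form a set of dimension at most $n-2$. Enlarge this set to a closed definable set $\mathcal I_0$ of dimension at most $n-2$, such that $\mathcal I\setminus\mathcal I_0$ is a hypersurface whose components have Gauss maps as in the statement. Stratify $\mathcal W$ and $\mathcal I$, compatibly with $\mathcal I_0$, so that each stratum of $\mathcal W$ maps submersively to a stratum of $\mathcal I$. The manifolds $S$ are the strata of the sets $\mathcal I$.

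Since the tori are dense, for one of the families there is a point $(x,p)\in\mathcal W$. Let $S$ be the stratum through $p$. There is a local $C^1$ section $q\mapsto(y(q),q)$ of $\mathcal W$ over $S$ with $y(p)=x$. So every $q\in S$ near $p$ satisfies
\[
\gamma\cdot q-Mt=O\bigl(|q-p|^2\bigr)
\]
for one of finitely many pairs $(\gamma,M)$. If the left side has non-zero value or differential at $p$, then the points $q$ satisfying this estimate have density zero at $p$. Therefore both vanish for some pair, which is \eqref{crit}.

If $\dim S=n-1$, then $p\notin\mathcal I_0$, so $x$ lies on a torus $L_b$ with $I(b)=p$. As $S$ is open in $\mathcal I$, it agrees near $p$ with the image of a neighbourhood of $b$. The class $\gamma_0$ of the orbit is normal to $S$ and satisfies $\gamma_0\cdot p=t$. Hence $\gamma=M\gamma_0$.
\end{proof}

\section{Rigidity of the spectrum}

\subsection{Counting coincidences}

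We need two counting theorems. The first is the block form of the Pila--Wilkie theorem \cite[Theorem 3.6]{P11}. Given a definable set $X$ and $\varepsilon>0$, its integer points of norm at most $R$ lie in $O(R^\varepsilon)$ \emph{blocks}. These are subsets of $X$ taken from finitely many definable families. Each is a connected manifold contained in an algebraic set of the same dimension and of bounded degree. The second theorem is from \cite{P95}. An irreducible affine variety of dimension $n$ and degree $d$ has $O(R^{n-1+1/d+\varepsilon})$ integer points of norm at most $R$. The constant depends only on $d$, $\varepsilon$ and the ambient dimension.

\begin{Proposition}\label{count}
Let $T\colon C\to\R$ come from a transcendental twist family. Let $Y\subset\R\times\R^n$ be definable and invariant under positive dilations, with finite fibres over $\R^n$. Put
\[
X=\{(k,\gamma)\in C\times\R^n\mid(T(k),\gamma)\in Y\}.
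\]
Let $\G$ be the set of $A\in\GL_n(\R)$ whose graph over some non-empty open subset of $C$ lies in $X$. Then $\G$ is finite.

Moreover, for $\kappa,\varepsilon>0$, all but $O(R^{n-1/2+\varepsilon})$ of the points $k\in C\cap\Z^n$ with $|k|\le R$ have the following property. If $(k,\gamma)\in X$ with $\gamma\in\Z^n$ and $|\gamma|\le\kappa R$, then $\gamma=Ak$ for a rational $A\in\G$ whose graph over a neighbourhood of $k$ lies in $X$.
\end{Proposition}

\begin{proof}
Over the complement of a nowhere dense definable set, $Y$ is locally a finite union of disjoint graphs of $C^1$ functions $\tau$. Each satisfies Euler's identity $d\tau_\gamma(\gamma)=\tau(\gamma)$. Finiteness of the fibres also shows that $T(k)$ is constant along any path in $X$ on which $\gamma$ is constant.

Suppose that the graph of $k\mapsto Ak+c$ over an open set lies in $X$. Then $A$ is invertible, for otherwise $T$ would be constant in the direction of $\ker A$. On a smaller open set we have $T(k)=\tau(Ak+c)$. Euler's identity for $T$ and for $\tau$ gives $d\tau(c)=0$, that is, $dT(A^{-1}c)=0$. By transcendence $c=0$, so $A\in\G$.

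The set $\G$ is definable. If it were infinite, it would contain a $C^1$ curve $A(u)$ with $\dot A\ne0$. By cell decomposition we would have $T(k)=\tau(A(u)k)$ on an open set of pairs $(u,k)$. Differentiating in $u$ and in $k$ gives $dT(A^{-1}\dot Ak)=0$, contrary to transcendence. So $\G$ is finite.

Now cover the integer points of $X$ of norm $O(R)$ by $O(R^\varepsilon)$ blocks $W$. If the projection of $W$ to $C$ has dimension less than $n$, then $W$ accounts for $O(R^{n-1})$ values of $k$. Assume that the projection has dimension $n$.

We claim that $\dim W=n$. Suppose that $\dim W>n$. Some open part of $W$ is a semialgebraic analytic manifold on which $k$ is a submersion and $\gamma$ has constant rank. The fibres of $\gamma$ have positive dimension, so locally there is a non-vanishing algebraic vector field tangent to them. Restrict it to a local algebraic section of the submersion $k$ and project it to $C$. The result $v$ is algebraic. It is non-zero, since a non-zero tangent vector cannot be killed by both $dk$ and $d\gamma$. It satisfies $dT(v)=0$, since $T$ is locally constant on the fibres of $\gamma$. This contradicts transcendence.

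So $W$ lies in an algebraic set of dimension $n$ and bounded degree. The components of degree at least two, and those of smaller dimension, contain $O(R^{n-1/2+\varepsilon})$ integer points. Consider a linear component of dimension $n$. If the first coordinates $k$ of its integer points lie in a hyperplane, it accounts for $O(R^{n-1})$ values of $k$. Otherwise it is the graph of a rational affine map $k\mapsto Ak+c$. The set of $k$ with $(k,Ak+c)\in X$ belongs to a definable family, so $O(R^{n-1})$ of its integer points lie outside its interior. If the interior is non-empty, then $c=0$ and $A\in\G$, and the interior points have the required property. Summing over the blocks and adjusting $\varepsilon$ completes the proof.
\end{proof}

\subsection{The rigidity theorem}

In $\Sigma'$ we use the homology bases fixed in the proof of Proposition~\ref{critical}.

\begin{Theorem}\label{main}
Let $\Sigma$ and $\Sigma'$ be integrable levels with $n$ degrees of freedom, and let $T\colon C\to\R$ come from a transcendental twist family in $\Sigma$. There is a finite set $\G\subset\GL_n(\Q)$ such that, for every $\varepsilon>0$, all but $O(R^{n-1/2+\varepsilon})$ of the points $k\in C\cap\Z^n$ with $|k|\le R$ have the following property.

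Every closed orbit of $\Sigma'$ with action $T(k)$ lies on a Liouville torus and has class $Ak$ for some $A\in\G$. The neighbouring tori form a twist family whose function $T'$ satisfies $T=T'\circ A$ near $k$.
\end{Theorem}

\begin{proof}
Apply Proposition~\ref{critical} to $\Sigma'$. For each $S$ and $M$ put
\[
Y_{S,M}=\{(t,\gamma)\mid\gamma\cdot p=Mt\text{ and }\gamma\perp T_pS\text{ for some }p\in S\}.
\]
This set is definable and invariant under dilations. Its fibres over $\R^n$ are finite, because a definable $C^1$ function has finitely many critical values. An orbit of action $T(k)$ with $|k|\le R$ gives a point $(T(k),\gamma)$ of some $Y_{S,M}$ with $\gamma$ integral and $|\gamma|=O(R)$. We apply Proposition~\ref{count} to each of these finitely many sets.

Suppose that $(T(k),Ak)\in Y_{S,M}$ for all $k$ in an open set, with $A$ invertible. On a smaller open set we can choose the point $p=p(k)$ to be a $C^1$ function. Differentiating $MT(k)=Ak\cdot p(k)$ and using $Ak\perp T_pS$ gives
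\[
M\,\nabla T(k)=A^{\mathsf T}p(k).
\]
The Hessian of $T$ has rank $n-1$, so $\dim S=n-1$. The normals $Ak$ fill an open set, so the Gauss map of $S$ is an embedding.

Hence, for all but $O(R^{n-1/2+\varepsilon})$ values of $k$, only strata of this kind occur. For them Proposition~\ref{critical} lets us take $M=1$. Near the point $(T(k),\gamma)$, the set $Y_{S,1}$ is the graph of the function $T'$ of the tori near the orbit. The conclusion is now that of Proposition~\ref{count}.
\end{proof}

Every open subcone of $C$ contains at least a constant times $R^n$ lattice points of norm at most $R$, for large $R$. This gives the first theorem of the outline, in the following form.

\begin{Corollary}\label{dense}
Suppose that in every open subcone of $C$ the points $k$ with $T(k)\in\Spec\Sigma'$ have positive upper density. This holds if $\Spec\Sigma\subset\Spec\Sigma'$. Then a dense open set of tori in the family have neighbourhoods isogenous to families in $\Sigma'$.

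On the other hand, if no subfamily is isogenous to a family in $\Sigma'$, then $T(k)\in\Spec\Sigma'$ for only $O(R^{n-1/2+\varepsilon})$ lattice points with $|k|\le R$.
\end{Corollary}

\begin{Example}[transcendence is needed]
The forms $k_1^2+k_2^2+k_3^2+k_4^2$ and $k_1^2+k_2^2+k_3^2+2k_4^2$ both represent all positive integers. The corresponding flat tori have the same length spectrum. No subfamilies are isogenous, since the ratio of the discriminants is not a rational square.
\end{Example}

\begin{Example}[finite covers are needed]
The hexagonal lattice is the union of its three sublattices of index two, and rotation by $2\pi/3$ permutes them. Take the norm $|k|(1+\delta e^{\cos3\theta})$, where $\theta$ is the argument of $k$ and $\delta>0$ is small. It is invariant under this rotation, and it is transcendental. The flat Finsler tori given by the lattice and by one of the sublattices have the same length spectrum, but their contact volumes differ by a factor of two.
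\end{Example}

\section{Geodesic flows}

\subsection{The Laplace spectrum}

We call an analytic metric on a closed manifold \emph{analytically integrable} if its unit cotangent bundle is an integrable level. The wave trace $\operatorname{Tr}e^{-it\sqrt\Delta}$ depends only on the Laplace spectrum, and its positive singularities lie in the length spectrum \cite{DG}. Some lengths may be lost through cancellation, so we need the following known description of the leading term.

Suppose that the fixed set of $\varphi_t$ consists of tori $Z$ in twist families. By the twist condition these are finite in number and clean. By \cite[Theorem 4.5]{DG} their contributions at $t$ have the same order, with leading coefficients $c_Z\,i^{-\sigma_Z}$ where $c_Z>0$. The integer $\sigma_Z$ is a Conley--Zehnder index \cite{Me}. In action-angle coordinates the linearised flow is a shear. So, up to a universal sign, $\sigma_Z$ is the value of the Maslov class of $Z$ on the orbit plus a term depending only on $n$ and the signature of the Hessian of the function $T$ of that family. This is the phase in the formula of Berry and Tabor \cite{BeT}.

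\begin{Theorem}\label{laplace}
Let $g$ and $g'$ be analytically integrable metrics with the same Laplace spectrum. Then every transcendental twist family of $g$ is, on a dense open subset, locally isogenous to families of Liouville tori of $g'$.
\end{Theorem}

\begin{proof}
The dimensions agree by Weyl's law. Apply Theorem~\ref{main} with both levels equal to the unit cotangent bundle of $g$. Let $D$ be a common denominator of the matrices in $\G$, and let $k\in C\cap4D\Z^n$ be non-exceptional. The fixed set of $\varphi_{T(k)}$ is non-empty and consists of tori in twist families. The classes $Ak$ of their orbits are divisible by four, so the Maslov classes contribute trivially to the phases. The identities $T=T'\circ A$ show that all the Hessians have the same signature.

The leading coefficients therefore have a common phase and cannot cancel. So $T(k)$ is a singularity of the wave trace, and hence a length for $g'$. These $k$ have positive density in every open subcone, and Corollary~\ref{dense} applies.
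\end{proof}

\subsection{Hyperbolic leaves}

For $n=2$, a \emph{hyperbolic leaf} is a component of a fibre of $f_2$ whose critical set is a non-empty union of hyperbolic closed orbits, along which $f_2$ is Morse--Bott. Such leaves occur on triaxial ellipsoids, and on surfaces of revolution whose radius is a Morse function with a waist.

\begin{Proposition}
The tori near a hyperbolic leaf form transcendental twist families, away from a discrete set of tori.
\end{Proposition}

\begin{proof}
Let $s$ be the difference between $f_2$ and its value on the leaf. In a suitable rational basis of cycles the actions have the standard form \cite{BF,Zu}
\[
I_1=I_1(s),\qquad I_2=a(s)+b(s)\log|s|.
\]
Here $I_1$, $a$ and $b$ are analytic at zero, $b(0)=0$, and $I_1(0)$, $I_1'(0)$, $b'(0)$ are non-zero.

The rotation number is $-I_2'/I_1'$. If it were constant, or if transcendence failed, then there would be a non-trivial polynomial relation between $I_2'/I_1'$ and $I_2/I_1$. Both are affine functions of $\log|s|$ with meromorphic coefficients. As the logarithm is transcendental over the meromorphic germs, the relation still holds when $\log|s|$ is replaced by an arbitrary number. The plane curve defined by the relation then contains, for every small $s\ne0$, a line of slope $bI_1'/(b'I_1)$. This slope is non-zero and tends to zero with $s$. So the curve contains infinitely many lines, which is impossible.
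\end{proof}

\section{Real forms and complexification}

\subsection{Algebraic levels}

\begin{Definition}
An \emph{algebraic level} consists of a smooth irreducible complex variety $S$ of dimension $n-1$, a polarised abelian scheme $\A\to S$ of relative dimension $n$, and an injective algebraic bundle map $\eta\colon TS\to H^{1,0}(\A/S)$ whose periods are closed $1$-forms on $S$. It has \emph{full monodromy} if the monodromy on $V=H_1(\A_s;\C)$ is Zariski dense in $\Sp(V)$.

A family of Liouville tori is a \emph{real form} of this level if $U$ embeds in $S$ as a totally real analytic submanifold and
\[
dI_i=\oint_{\gamma_i}\eta,
\]
where $\gamma_1,\dots,\gamma_n$ are rational cycles spanning a Lagrangian subspace $\Lambda\subset V$. An integrable level is a real form of algebraic levels if such families are dense in it.
\end{Definition}

The motivating case is an algebraic integrable system with holomorphic symplectic form $\Omega$ and a compatible real-symplectic structure, in the sense of \cite{AF}. Suppose that the general fibre over the complex energy level is open in an abelian variety on which the flows are linear. Then $S$ is an open subset of the energy level in the base, and $\eta(u)$ is the contraction of $\Omega$ with a lift of $u$. The subspace $\Lambda$ is the part of $V$ fixed by the real structure.

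We recall the relevant differential Galois theory, for which see \cite[Section 2]{BCFN}. Consider pairs $(\gamma,f)$, where $\gamma$ is a flat section of $V$ and $df=\oint_\gamma\eta$. They are the solutions of an algebraic flat connection, and they form an extension $\widetilde V$ of $V$ by the constants. The Zariski closure of a horizontal leaf in the frame bundle is a principal bundle $P\to S$ under the Galois group $G$. Each function $f$, and each period, extends to a regular function $(s,g)\mapsto f^g(s)$ on $P$. Algebraic relations between these functions and their derivatives are preserved by $f\mapsto f^g$.

The group $G$ maps onto the Zariski closure of the monodromy of $V$, whose identity component is semisimple \cite[4.2.9]{De}. The kernel consists of translations $(\gamma,f)\mapsto(\gamma,f+a(\gamma))$ with $a\in V^*$. When $G$ is connected, a Levi subgroup $L$ splits $\widetilde V$ as $V\oplus\C$. This singles out a local $V^*$-valued primitive $J$ of $\eta$, and there are constants $c_i$ with
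\begin{equation}\label{conj}
I_i^g=J(g\gamma_i)+c_i\qquad\text{for }g\in L.
\end{equation}
If the monodromy is full, then
\begin{equation}\label{nonzero}
\oint_\gamma\eta\not\equiv0\qquad\text{for every non-zero }\gamma\in V,
\end{equation}
since the cycles with vanishing period form a proper invariant subspace.

\begin{Proposition}\label{auto}
A twist family which is a real form of an algebraic level with full monodromy is transcendental.
\end{Proposition}

\begin{proof}
Suppose that $dT(v)=0$ for an algebraic field $v\neq0$. Restrict $v$ to a general affine hyperplane in $C$. The identity $v\cdot I=0$ shows that the pairs $([\nu],I)$ lie in a proper algebraic subset of $\mathbb P^{n-1}\times\C^n$. Since $[\nu]$ is a rational function of $dI$, so do all their Galois conjugates.

The stabiliser of $\Lambda$ in $L\cong\Sp(V)$ acts on $\Lambda$ through all of $\GL_n(\C)$. By \eqref{conj} it sends $([\nu],I-c)$ to $([B^{-\mathsf T}\nu],B(I-c))$ with $B$ arbitrary. This orbit is open unless $\nu\cdot(I-c)=0$. Hence $T(k)=k\cdot c$, which is impossible because the Hessian of $T$ has rank $n-1$.
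\end{proof}

\subsection{Real isogenies are algebraic}

Two algebraic levels are \emph{isogenous} if there is a variety $W$ with \'etale maps to $S$ and $S'$, and an invertible $\phi\in\operatorname{Hom}(\A_W,\A'_W)\otimes\Q$ with $\phi^*\eta'=\eta$.

We use the Ax--Schanuel theorem in the following form \cite[Theorem A]{BCFN}. Suppose that the Galois group $G$ of a principal bundle $P$ is \emph{sparse}, meaning that no proper analytic subgroup is Zariski dense. Let $\Gamma$ be an irreducible analytic subset of a leaf whose projection to the base is Zariski dense. Then every algebraic subvariety of $P$ containing $\Gamma$ has dimension at least $\dim\Gamma+\dim G$.

A connected group with semisimple Levi subgroup is sparse. Indeed, a Zariski dense subalgebra contains $[\mathfrak g,\mathfrak g]$ by Chevalley's theorem. The quotient $G/[G,G]$ is a vector group, in which every subalgebra is algebraic.

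\begin{Theorem}\label{algebraic}
Let two isogenous twist families be real forms of algebraic levels $(S,\A,\eta)$ and $(S',\A',\eta')$, and suppose that the first has full monodromy. Then the map $\psi\colon U\to U'$ is algebraic and the two levels are isogenous, by a map $\phi$ which takes $\Lambda$ to $\Lambda'$.
\end{Theorem}

\begin{proof}
After a rational change of the cycles $\gamma'_i$ we have $I=I'\circ\psi$. Extend $\psi$ to a local biholomorphism. Let $\Gamma$ be its graph and $W\subset S\times S'$ the Zariski closure of $\Gamma$. Replace $W$ by a finite \'etale cover of its smooth part, so that the Galois group $G$ of $\widetilde V\oplus\widetilde V'$ over $W$ is connected. Let $P\to W$ be the corresponding principal bundle. A Levi subgroup $L$ of $G$ is semisimple, and it gives primitives $J$ and $J'$ as in \eqref{conj}.

For $p\in\Gamma$ define
\[
\delta_p\colon G\to\C^n,\qquad\delta_p(g)=I^g(p)-I'^g(p).
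\]
We claim that $\delta_p$ is never a submersion at the identity. Otherwise the algebraic set $\{I=I'\}\subset P$ would be smooth of codimension $n$ at $(p,1)$. Its component through this point would contain the lift of $\Gamma$ and would have dimension at most $(2n-2)+\dim G-n$. This is less than $\dim\Gamma+\dim G$, contrary to the Ax--Schanuel theorem.

Since $W\to S$ is dominant, some simple factor $L_0$ of $L$ maps isomorphically onto $\Sp(V)$. If $L_0$ acted trivially on $V'$, then \eqref{conj} would make $\delta_p$ a submersion wherever $I\ne c$. So $L_0$ acts non-trivially on the $2n$-dimensional space $V'$, which must be its standard representation. It follows that $L=L_0$, and that the flat homomorphisms $V\to V'$ over $W$ form a line defined over $\Q$. By the theorem of the fixed part \cite[Section 4]{De} this line is a Hodge structure, necessarily of type $(0,0)$. It is therefore spanned by an isogeny, which we use to identify $V'$ with $V$.

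For $e\in\C^n$ write $\gamma_e=\sum e_i\gamma_i$ and $\gamma'_e=\sum e_i\gamma'_i$. The Lie algebra of $\Sp(V)$ contains the maps $x\mapsto\langle v,x\rangle v$. As $\delta_p$ is not a submersion, there is $e\ne0$, depending on $p$, with
\[
\langle v,\gamma_e\rangle\,J(v)=\langle v,\gamma'_e\rangle\,J'(v)\qquad\text{for all }v\in V.
\]
By \eqref{nonzero}, for general $p\in\Gamma$ the covector $J$ does not lie in the proper subspace $\langle\,\cdot\,,\Lambda'\rangle$ of $V^*$. Unique factorisation then gives a scalar $m\neq0$ with $\gamma'_e=m\gamma_e$ and $J=mJ'$. The first equation allows only finitely many values of $m$, so one value serves on all of $\Gamma$. The identity $I=I'$ now says that $J(\gamma_i-\gamma'_i/m)$ is constant. By \eqref{nonzero} we have $\gamma'_i=m\gamma_i$, so $m$ is rational. Let $\phi$ be $m$ times our identification. Then $\phi(\gamma_i)=\gamma'_i$, and $J=\phi^*J'$ on $\Gamma$.

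It remains to show that $\dim W=n-1$. The unipotent radical of $G$ translates $J-\phi^*J'$ by the elements of an $L$-submodule of $V^*$. If this were all of $V^*$, then $\delta_p$ would be a submersion, so it is zero. Thus $G$ acts linearly on the components of $J-\phi^*J'$. Their common zero set in $P$ is algebraic and $G$-invariant, and it contains the lift of $\Gamma$. As $\Gamma$ is Zariski dense in $W$, the zero set is all of $P$.

Differentiating gives $\eta=\phi^*\eta'$ on $TW$. Both $\eta$ and $\eta'$ are injective, so a tangent vector to $W$ which projects to zero in one of $S$ and $S'$ is zero. Hence $W$ is \'etale over both.
\end{proof}

Together, Proposition~\ref{auto}, Corollary~\ref{dense} and Theorem~\ref{algebraic} give the second theorem of the outline.

\begin{Corollary}\label{hear}
Suppose that $\Sigma$ contains a twist family which is a real form of an algebraic level with full monodromy. Let $\Sigma'$ be a real form of algebraic levels, with the same number of degrees of freedom. If $\Spec\Sigma\subset\Spec\Sigma'$, then one of the algebraic levels of $\Sigma'$ is isogenous to that of $\Sigma$, by an isogeny which matches the real cycles.
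\end{Corollary}

\begin{Example}[ellipsoids]
Consider the ellipsoid $\sum_{i=0}^nx_i^2/a_i=1$ with $0<a_0<\dots<a_n$ and $n\ge2$. Put $A(x)=\prod_i(x-a_i)$ and $Q(x)=\prod_{j=1}^{n-1}(x-c_j)$. By Jacobi's separation of variables, the $c_j$ parametrise the Liouville tori of the geodesic flow. Up to rational factors, the actions are the periods of
\[
\alpha=\frac{xQ(x)\,dx}{2y}\qquad\text{on the curve}\qquad y^2=-xA(x)Q(x)
\]
over $n$ disjoint real ovals. The curve has genus $n$, and the forms $\partial_j\alpha=\partial\alpha/\partial c_j$ are holomorphic and independent. The Jacobians therefore form an algebraic level with $\eta(\partial_j)=\partial_j\alpha$. Moving a single branch point already gives full monodromy \cite[Section 10.1]{KS}.

We check the twist condition; compare \cite{Kn}. For $i\ne j$ the form $\partial_i\partial_j\alpha$ is a combination of $\partial_i\alpha$ and $\partial_j\alpha$. So the second fundamental form of $I(U)$ is diagonal. Its entries are the periods of the forms $\partial_j^2\alpha$ over the cycle $\sum\nu_i\gamma_i$. Suppose that one entry vanished identically. By Galois conjugation, $\partial_j^2\alpha$ would vanish on the general cycle annihilated by all the $\partial_i\alpha$, and so would be cohomologous to a holomorphic form. Its only pole is a double pole. We would obtain a meromorphic function with a single simple pole, which is impossible in positive genus.

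Hence the twist condition holds on a dense open set of tori, and the resulting families are transcendental. Any analytically integrable metric with the Laplace spectrum of the ellipsoid, or with its dimension and length spectrum, has a geodesic flow which is locally isogenous to that of the ellipsoid along a dense open set of the ellipsoid's tori. If that flow is itself a real form of algebraic levels, then the spectrum also determines the family of Jacobians up to isogeny.
\end{Example}

\section{Concluding comments and scope for further work}

Theorem~\ref{main} says nothing about families whose function $T$ is algebraic. The flat tori above show that some of these must be excluded, and it would be interesting to know whether quadratic forms are essentially the only exceptions. This is a question about the value sets of algebraic functions, and it needs arithmetic tools.

We have recovered the flow on open sets of tori, and only among analytically integrable systems. We have not shown how the local isogenies fit together across singular fibres, nor that isospectral integrable metrics are isometric. In classes where the actions determine the metric, Theorem~\ref{laplace} reduces the latter problem to a study of finitely many rational matrices for each family.

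Corollary~\ref{hear} assumes that the complex fibres are abelian varieties. The spherical pendulum of \cite{AF} has semi-abelian fibres, and the energy levels of compact real forms need not be of contact type. Theorem~\ref{main} applies to the levels of contact type whenever transcendence can be checked. Recovering the complexification in these cases would require a version of Theorem~\ref{algebraic} for mixed Hodge structures.

\end{document}
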